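\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Ha}{\mathbb H^n}
\newcommand{\one}{\mathbf 1}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}

\title[Spherical means on the discrete Heisenberg group]
{Sharp spherical maximal theorems\\ on the discrete Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove analogues of the Magyar--Stein--Wainger theorem on the integer Heisenberg group of dimension $2n+1$. For $n\ge4$, the maximal function over the lattice points of Kor\'anyi spheres is bounded on $\ell^p$ exactly when $p>\frac{n+1}{n-1}$, and is of weak type at the endpoint. For horizontal spheres the exact condition is $n\ge3$ and $p>\frac n{n-1}$. The latter is also the exact condition for boundedness along all lacunary sequences of spheres of either kind. Pointwise ergodic theorems follow. The proofs rest on a circle method over the Gaussian integers.
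\end{abstract}
\maketitle

\section{Introduction and the main results}

The spherical maximal function on $\R^d$ is bounded on $L^p$ precisely for $p>\frac d{d-1}$. This is due to Stein \cite{St} for $d\ge3$ and to Bourgain \cite{B1} for $d=2$. For lacunary radii every $p>1$ is allowed, by a theorem of C.~P.~Calder\'on \cite{CPC}. On the lattice $\Z^d$ arithmetic changes the answer. After initial work of Magyar \cite{M1}, Magyar, Stein and Wainger \cite{MSW} proved that the maximal function over the integer points of spheres is bounded on $\ell^p(\Z^d)$, $p<\infty$, if and only if $d\ge5$ and $p>\frac d{d-2}$. Ionescu \cite{I} obtained restricted weak type at the endpoint, and Magyar \cite{M2} the pointwise ergodic theorem.

The continuous theory has been carried over to the Heisenberg group $\Ha=\C^n\times\R$. We write its group law and its Kor\'anyi norm as
\[
(z,t)(w,s)=\big(z+w,\ t+s+2\Im(z\cdot\bar w)\big),\qquad |(z,t)|=(|z|^4+t^2)^{1/4}.
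\]
(Our central variable is four times that of \cite{GT}.) There are two natural families of spheres. For Kor\'anyi spheres, Cowling \cite{Co} proved the maximal theorem for $p>\frac{2n+1}{2n}$, and Ganguly and Thangavelu \cite{GT} proved the lacunary theorem for $p>1$, $n\ge2$. The horizontal spheres $\{(z,0):|z|=r\}$ were introduced by Nevo and Thangavelu \cite{NeT} with a view to ergodic theorems, and the sharp range $p>\frac{2n}{2n-1}$, $n\ge2$, was found in \cite{MS,NaT}. See \cite{BHRT,GHW,RS,Sr} for later developments.

This paper establishes the arithmetic versions of these theorems. Let $\Gamma=\Z[i]^n\times\Z\subset\Ha$ be the discrete Heisenberg group, with convolution $f*K(g)=\sum_{h\in\Gamma}f(gh^{-1})K(h)$. For positive integers $a$ and $\lambda$ put
\[
S_a=\{(z,0)\in\Gamma:|z|^2=a\},\qquad \Sigma_\lambda=\{g\in\Gamma:|g|^4=\lambda\}.
\]
We consider only those $a$ and $\lambda$ for which these sets are nonempty, and define
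\[
A_af=\frac{f*\one_{S_a}}{|S_a|},\quad B_\lambda f=\frac{f*\one_{\Sigma_\lambda}}{|\Sigma_\lambda|},\qquad
A_*f=\sup_a|A_af|,\quad B_*f=\sup_\lambda|B_\lambda f|.
\]
The first result is the discrete form of Cowling's theorem.

\begin{thm}\label{thm:K}
Let $n\ge4$. Then $B_*$ is bounded on $\ell^p(\Gamma)$ if and only if $p>\frac{n+1}{n-1}$. For $p=\frac{n+1}{n-1}$ it is of weak type $(p,p)$.
\end{thm}

The group law is essential here. With the commutative convolution of $\Z^{2n+1}$ the same maximal function is unbounded for every finite $p$; see Section 6. For horizontal spheres we have the answer in every dimension.

\begin{thm}\label{thm:H}
Let $n\ge1$ and $1\le p<\infty$. Then $A_*$ is bounded on $\ell^p(\Gamma)$ if and only if $n\ge3$ and $p>\frac n{n-1}$.
\end{thm}

Passing to the quotient by the centre, one recovers the Magyar--Stein--Wainger inequality in the even dimensions $d=2n$.

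Call a sequence $(\lambda_j)$ lacunary if $\inf_j\lambda_{j+1}/\lambda_j>1$. The discrete counterpart of the lacunary theorem of \cite{GT} reads as follows.

\begin{thm}\label{thm:L}
Let $n\ge1$ and $1\le p<\infty$. The operator $\sup_j|B_{\lambda_j}f|$ is bounded on $\ell^p(\Gamma)$ for every lacunary sequence $(\lambda_j)$ if and only if $n\ge3$ and $p>\frac n{n-1}$. For $n\ge3$ there is a lacunary sequence for which even weak type fails at $p=\frac n{n-1}$. Both statements also hold for the means $A_a$.
\end{thm}

Thus lacunarity does not enlarge the range for horizontal spheres at all. This differs from $\Ha$, and also from $\Z^d$, where Kesler, Lacey and Mena \cite{KLM} proved lacunary bounds for $p>\frac{d-2}{d-3}$, $d\ge5$. The obstruction comes from subgroups of $\Gamma$ attached to the primes that split in $\Z[i]$.

Now let $\Gamma$ act on the right on a probability space $(X,\mu)$, preserving $\mu$. Define $f*K(x)=\sum_hf(xh^{-1})K(h)$, and hence $A_af$ and $B_\lambda f$. Let $\mathcal E$ be the conditional expectation onto the $\sigma$-algebra generated by the sets that are invariant under some subgroup of finite index.

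\begin{thm}\label{thm:E}
Let $f\in L^p(X)$ and $f_0=f-\mathcal Ef$.
\begin{enumerate}
\item If $n\ge3$ and $p>\frac n{n-1}$, then almost everywhere $A_af_0\to0$ as $a\to\infty$. Also $B_{\lambda_j}f_0\to0$ almost everywhere, for each lacunary sequence $(\lambda_j)$.
\item If $n\ge4$ and $p\ge\frac{n+1}{n-1}$, then almost everywhere $B_\lambda f_0\to0$ as $\lambda\to\infty$.
\end{enumerate}
In particular, if every subgroup of finite index acts ergodically, the corresponding means of $f$ converge almost everywhere to $\int f\,d\mu$.
\end{thm}

The term $\mathcal Ef$ cannot be ignored: the character $(z,t)\mapsto(-1)^{|z|^2}$ is an eigenfunction of $A_a$ with eigenvalue $(-1)^a$.

One case is left open, namely the full operator $B_*$ for $n=3$. There we show that $p>2$ is necessary, and that the supremum over $\Lambda\le\lambda\le2\Lambda$ is bounded on $\ell^2$ uniformly in $\Lambda$, but we do not sum over the scales. For $n\le2$, $B_*$ is unbounded for all finite $p$.

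To our knowledge these discrete operators have not been estimated before. The closest noncommutative results are those of Ionescu, Magyar, Stein and Wainger \cite{IMSW} and of Ionescu, Magyar, Mirek and Szarek \cite{IMMS}, which concern averages along polynomial maps in groups of step two. In those problems positivity reduces the maximal function to dyadic scales, and a small power saving on the minor arcs is enough. Here each dyadic scale carries many disjoint spheres, and we need the optimal saving. Lattice points in Kor\'anyi balls and near Kor\'anyi spheres are counted in \cite{GNT,Ga,ST}.

Our starting point is that both kinds of spheres are unions of level sets of the $\Z[i]$-valued function $|z|^2+it$. We detect these by a complex frequency $\xi$. After a Fourier transform in $t$, the quadratic phase and the group law combine into the single bilinear phase $\Re(\xi\,z\cdot\bar y)$. The norm of the resulting operator is governed by the approximation of $\xi$ by Gaussian rationals, and these serve as the centres of the major arcs.

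Several tools are borrowed. The use of H\"older's inequality with moments of Ramanujan sums comes from \cite{KLM}, and the moment bound over $\Z$ from Bourgain \cite{B2}. Factoring a major arc through a congruence subgroup, with errors controlled by almost orthogonality, is in the spirit of \cite{IMSW,IMMS}. Bounding theta sums by short lattice vectors is a standard method; see \cite{BGHM}. That lacunary radii can run through all residue classes, and so cause trouble, was noticed by Zienkiewicz; see \cite{Hu}.

Section 2 contains preliminaries and the basic operator estimate. In Section 3 we decompose the spherical means and estimate the pieces near $\ell^1$. Their $\ell^2$ estimates occupy Section 4. The positive results are deduced in Section 5, and the necessary conditions in Section 6.

\section{Preliminaries}

Until Section 6 we assume $n\ge3$. We write $e(x)=e^{2\pi ix}$, $\langle\xi,\zeta\rangle=\Re(\xi\bar\zeta)$, $\T=\R/\Z$ and $\T^2=\C/\Z[i]$. The distance from $\theta\in\R$ to $\Z$ is $\|\theta\|$, and $\delta_h$ is the unit mass at $h$. The letters $N\ge4$ and $H\ge1$ denote powers of $2$. Estimates containing $\eps$ hold for every small $\eps>0$. Implied constants may depend on $n$, $\eps$ and the exponents involved. It suffices to prove maximal inequalities for finitely supported functions.

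\subsection{Lattice points on the spheres}
Put
\[
\rho(z,t)=|z|^2+it,\qquad S_c=\{g\in\Gamma:\rho(g)=c\}\quad(c\in\Z[i]).
\]
This extends the earlier definition of $S_a$, and $\Sigma_\lambda=\bigcup_{|c|^2=\lambda}S_c$. Let $r_d(a)$ be the number of representations of $a$ as a sum of $d$ squares. It is classical that $r_{2n}(a)\approx a^{n-1}$ for $a\ge1$ when $n\ge3$; see \cite{Gr}. One of the numbers $\pm c,\pm ic$ has real part at least $|c|/\sqrt2$. Hence
\begin{equation}\label{eq:count}
|S_a|\approx a^{n-1},\qquad|\Sigma_\lambda|\approx r_2(\lambda)\,\lambda^{(n-1)/2}.
\end{equation}

Fix an even Schwartz function $\psi\ge0$ on $\R$, positive on $[-1,1]$, with $\int\psi=1$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. Define
\[
\Psi_N(z,t)=N^{-2n-2}e^{-\pi|z|^2/N^2}\psi(t/N^2),\qquad \sigma_{N,c}=N^4\Psi_N\one_{S_c}.
\]
The function $\Psi_N$ is constant on $S_c$, and comparable to $N^{-2n-2}$ there if $|c|\le N^2$. Let $N$ be least with $a\le N^2$, respectively $\lambda\le N^4$. Then \eqref{eq:count} gives
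\begin{equation}\label{eq:red}
A_af=\omega\,f*\sigma_{N,a},\qquad B_\lambda f=\sum_{|c|^2=\lambda}\omega_c\,f*\sigma_{N,c},
\end{equation}
with nonnegative coefficients satisfying $\omega\lesssim1$ and $\sum_c\omega_c\lesssim1$.

\subsection{Congruence subgroups and transference}
For an integer $D\ge1$ let $\Gamma_D$ consist of the elements of $\Gamma$ with all coordinates divisible by $D$. It is a normal subgroup whose cosets are the $D^{2n+1}$ residue classes modulo $D$. Put
\[
W_{N,D}=D^{2n+1}\Psi_N\one_{\Gamma_D},\qquad M_Df=\sup_{N\ge D}|f|*W_{N,D}.
\]
For $R\ge D$ the ball $|g|\le R$ contains $\approx R^{2n+2}D^{-2n-1}$ points of $\Gamma_D$. The Vitali covering argument on each coset therefore shows that $M_D$ is of weak type $(1,1)$ and bounded on $\ell^p$, $p>1$, uniformly in $D$.

Since $\Gamma$ is amenable, Calder\'on's transference principle applies \cite{APC,Ne}. It says that a strong or weak type $(p,p)$ maximal inequality on $\Gamma$, for a countable family of kernels in $\ell^1(\Gamma)$, implies the same inequality for every measure preserving action of $\Gamma$.

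\subsection{Fourier transform in the central variable}
For $\eta\in\T$ let $f^\eta(z)=\sum_tf(z,t)e(-\eta t)$, so that $\|f\|_2^2=\int_\T\|f^\eta\|_2^2\,d\eta$. For $\xi=\alpha+i\theta$ we introduce the kernel
\[
K_{N,\xi}=\Psi_N\,e(\langle\xi,\rho\rangle)
\]
on $\Gamma$, and the operator
\[
T_{N,\xi}u(z)=N^{-2n}\sum_{w\in\Z[i]^n}u(z-w)\,e^{-\pi|w|^2/N^2}e\big(\alpha|w|^2-2\theta\,\Im(z\cdot\bar w)\big)
\]
on $\ell^2(\Z[i]^n)$. The group law and Poisson summation in the central variable give
\begin{equation}\label{eq:fibre}
(f*K_{N,\alpha+i\theta})^\eta=\varphi_N(\eta-\theta)\,T_{N,\alpha+i\eta}f^\eta,\qquad
\varphi_N(\eta)=\sum_{j\in\Z}\hat\psi\big(N^2(\eta+j)\big).
\end{equation}
Here $|\varphi_N|\le1$, and $\varphi_N(\eta)=0$ unless $\|\eta\|\le N^{-2}$.

Define the \emph{height} of $\xi\in\T^2$ by
\[
\hh_N(\xi)=\min\big\{\max(|q|,\,N^2|q\xi-j|):\ (q,j)\in\Z[i]^2\setminus\{(0,0)\}\big\}.
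\]
Clearly $\hh_N\ge1$, and
\begin{equation}\label{eq:stable}
\hh_N(\xi)\le2\hh_N(\xi')\quad\text{if }|\xi-\xi'|\le N^{-2}.
\end{equation}

\begin{lem}\label{lem:gauss}
For all $\xi$ we have $\|T_{N,\xi}\|_{2\to2}\lesssim\hh_N(\xi)^{-n}$.
\end{lem}

\begin{proof}
The operator is the $n$-th tensor power of the corresponding operator $T$ on $\ell^2(\Z[i])$, so we must show $\|T\|\lesssim\hh_N(\xi)^{-1}$. With $y=z-w$, the kernel of $T$ is
\[
N^{-2}e^{-\pi|z-y|^2/N^2}\,e\big(\alpha|z|^2+\alpha|y|^2-2\Re(\xi z\bar y)\big).
\]
Put $h=y-y'$ and $m=(y+y')/2$. By Poisson summation,
\begin{align*}
|T^*T(y,y')|&=N^{-4}e^{-\pi|h|^2/(2N^2)}\Big|\sum_{z\in\Z[i]}e^{-2\pi|z-m|^2/N^2}e\big(2\Re(\xi z\bar h)\big)\Big|\\
&\le N^{-2}e^{-\pi|h|^2/(2N^2)}\sum_{j\in\Z[i]}e^{-\pi N^2|2\bar h\xi-j|^2/2}.
\end{align*}
Schur's test, with $q=2\bar h$, now gives
\[
\|T\|^2\le N^{-2}\sum_{v\in L}e^{-\pi|v|^2/8},\qquad L=\big\{\big(q/N,\ N(q\xi-j)\big):q,j\in\Z[i]\big\}.
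\]
The set $L$ is a $\Z[i]$-lattice in $\C^2$ whose determinant has modulus one. Let $v_1$ be a shortest nonzero vector and $s=|v_1|$. Then $s\ge\hh_N(\xi)/N$, and $s\lesssim1$ by Minkowski's theorem. As $\Z[i]$ is a principal ideal domain, $v_1$ extends to a basis $v_1,v_2$, and $v_2$ is at distance $1/s$ from $\C v_1$. Thus for some $x\in\C$,
\[
|j_1v_1+j_2v_2|^2=s^2|j_1+xj_2|^2+s^{-2}|j_2|^2 .
\]
Summing over $j_1$ and then $j_2$, we find that the sum over $L$ is $O(s^{-2})$. Hence $\|T\|^2\lesssim(Ns)^{-2}\le\hh_N(\xi)^{-2}$.
\end{proof}

\section{A decomposition of the spherical means}

For $r\in\mathbb Q(i)$ let $q_r$ be the modulus of its reduced denominator in $\Z[i]$. Fix a smooth radial $\Phi:\C\to[0,1]$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $1\le H\le N/4$ put
\[
m_{N,H}(\xi)=\sum_{r\in\mathbb Q(i),\ q_r\le H}\Phi\big(N^2q_r(\xi-r)/H\big).
\]
This is a function on $\T^2$. Its terms have disjoint supports, because $|r-r'|\ge1/(q_rq_{r'})$ for $r\ne r'$, while the two radii add up to at most $4H^2/(N^2q_rq_{r'})$. Moreover $m_{N,H}(\xi)=1$ if $\hh_N(\xi)\le H$, as one sees by taking $r=j/q$ for a minimizing pair $(q,j)$.

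Complete the definition by $m_{N,1/2}=0$ and $m_{N,N/2}=1$. For $1\le H\le N/2$ set $\Delta_{N,H}=m_{N,H}-m_{N,H/2}$. These functions add up to $1$, and
\begin{equation}\label{eq:supp}
0\le\Delta_{N,H}\le m_{N,H}\le1,\qquad \hh_N(\xi)>H/2\ \text{ whenever }\Delta_{N,H}(\xi)\ne0 .
\end{equation}
By orthogonality of characters, $\sigma_{N,c}=\sum_{H\le N/2}\sigma^H_{N,c}$, where
\begin{equation}\label{eq:piece}
\sigma_{N,c}^H=N^4\int_{\T^2}\Delta_{N,H}(\xi)\,e(-\langle\xi,c\rangle)\,K_{N,\xi}\,d\xi .
\end{equation}
Equivalently,
\begin{equation}\label{eq:kernel}
\sigma^H_{N,c}(g)=\Psi_N(g)\,(R_{N,H}-R_{N,H/2})(\rho(g)-c),\qquad
R_{N,H}(\zeta)=N^4\int_{\T^2}m_{N,H}(\xi)e(\langle\xi,\zeta\rangle)\,d\xi .
\end{equation}

To estimate $R_{N,H}$ we use Ramanujan sums over $\Z[i]$. Let $C_q(\zeta)$ be the sum of $e(\langle r,\zeta\rangle)$ over all $r\in\mathbb Q(i)/\Z[i]$ with reduced denominator $q$. Sums over denominators and divisors are taken up to units. Since $\sum_{d\mid q}C_d(\zeta)=|q|^2\one_{q\mid\bar\zeta}$, M\"obius inversion gives $|C_q(\zeta)|\le\sum_{d\mid q,\,d\mid\bar\zeta}|d|^2$. Consequently
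\begin{equation}\label{eq:ram}
\sum_{0<|q|\le H}|q|^{-2}|C_q(\zeta)|\lesssim\tau_H(\zeta)\log(2H),
\end{equation}
where $\tau_H(\zeta)$ is the number of divisors $d$ of $\zeta$ with $0<|d|\le H$. We shall use the divisor bound: a nonzero $\zeta\in\Z[i]$ has $O(|\zeta|^\eps)$ divisors.

\begin{lem}\label{lem:R}
Let $k\ge1$ be an integer. The following hold uniformly in $x\in\Z$.
\begin{enumerate}
\item If $I$ is an interval of at least $H^{2k}$ integers, then $\sum_{y\in I}\tau_H(x+iy)^k\lesssim H^\eps|I|$.
\item If $H\le N/2$, then $|R_{N,H}|\lesssim H^4$ on $\Z[i]$, and
\[
\sum_{y\in\Z,\ x+iy\ne0}|R_{N,H}(x+iy)|^k\lesssim N^2H^{2k+\eps}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given $d_1,\dots,d_k$ of modulus at most $H$, let $l\le H^{2k}$ be the least positive integer divisible by all of them. The integers $y$ for which every $d_j$ divides $x+iy$ lie in one residue class modulo $l$, so at most $2|I|/l$ of them are in $I$. By the divisor bound each $l$ arises from $O(H^{\eps/2})$ tuples. Now sum over $l$.

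(2) If $H=N/2$, then $R_{N,H}=N^4\one_{\{0\}}$ and both claims are clear. Otherwise
\[
R_{N,H}(\zeta)=\sum_{0<|q|\le H}\frac{H^2}{|q|^2}\,\hat\Phi\Big(\frac{H\zeta}{|q|N^2}\Big)\,C_q(\zeta).
\]
The first claim follows from $|C_q|\le|q|^2$. By \eqref{eq:ram},
\[
|R_{N,H}(\zeta)|\lesssim H^2\log(2H)\,\tau_H(\zeta)\,(1+|\zeta|/N^2)^{-3}.
\]
If $N\ge H^k$, split the sum over $y$ into intervals of length $N^2$ and apply (1). If $N<H^k$, the divisor bound gives $\tau_H(\zeta)^k\lesssim|\zeta|^{\eps/(2k)}\le H^\eps(1+|\zeta|/N^2)$ for $\zeta\ne0$, and we sum directly.
\end{proof}

In particular,
\begin{equation}\label{eq:crude}
|\sigma^H_{N,c}|\lesssim H^4\Psi_N .
\end{equation}
This suffices for Theorem \ref{thm:K}. For the other theorems we need a better bound, which is available when the central coordinate of the sphere is not free. Fix, for each $N$, a probability measure $\nu_N$ on $\Z$, and define
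\[
\mathcal N_Hf=\sup_{N\ge2H}\ \sum_{b\in\Z}\nu_N(b)\,\sup_{a\in\Z}|f*\sigma^H_{N,a+ib}| .
\]
All estimates for $\mathcal N_H$ will be uniform in the choice of the $\nu_N$.

\begin{prop}\label{prop:ls}
For $1<s<\infty$ we have $\|\mathcal N_Hf\|_s\lesssim H^{2+\eps}\|f\|_s$.
\end{prop}

\begin{proof}
Choose an integer $k\ge2$ with conjugate exponent $k'<s$, and let $c=a+ib$. Summing first in the central variable by Lemma \ref{lem:R}(2), we get
\[
\sum_{h\notin S_c}\Psi_N(h)\,\big|(R_{N,H}-R_{N,H/2})(\rho(h)-c)\big|^k\lesssim H^{2k+\eps}.
\]
Use \eqref{eq:kernel} and H\"older's inequality off $S_c$, and \eqref{eq:crude} on $S_c$. This gives
\[
|f*\sigma^H_{N,c}|\lesssim H^{2+\eps}\big(M_1|f|^{k'}\big)^{1/k'}+H^4\,|f|*(\Psi_N\one_{\{t=b\}}).
\]
The first term does not depend on $N$ or $c$ and obeys the required bound. The second does not depend on $a$, and $\|\Psi_N\one_{\{t=b\}}\|_1\lesssim N^{-2}$. Its contribution to $\|\mathcal N_Hf\|_s$ is therefore $\lesssim\sum_{N\ge2H}H^4N^{-2}\|f\|_s\lesssim H^2\|f\|_s$.
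\end{proof}

\section{The $\ell^2$ estimates}

We begin with a single scale.

\begin{prop}\label{prop:single}
For $H\le N/2$ and $b\in\Z$,
\begin{align}
\Big\|\sup_{c\in\Z[i]}|f*\sigma^H_{N,c}|\Big\|_2&\lesssim\big(H^{2-n+\eps}+H^{4-n}N^{-1}\big)\|f\|_2,\label{eq:two}\\
\Big\|\sup_{a\in\Z}|f*\sigma^H_{N,a+ib}|\Big\|_2&\lesssim H^{2-n+\eps}\|f\|_2.\label{eq:one}
\end{align}
\end{prop}

\begin{proof}
Let $\Theta(\theta)=N^2\int_\T m_{N,H}(\alpha+i\theta)\,d\alpha$. Its Fourier coefficients are the numbers $N^{-2}R_{N,H}(iy)$, $y\in\Z$. By Lemma \ref{lem:R}(2) with $k=2$, the function $\Theta$ and its mean $\Theta_0$ satisfy
\[
\Theta_0\lesssim H^4N^{-2},\qquad\|\Theta-\Theta_0\|_{L^2(\T)}\lesssim H^{2+\eps}N^{-1}.
\]
Let $\Omega=\{\theta:\Theta(\theta)>2\Theta_0\}$. On $\Omega$ we have $\Theta\le2(\Theta-\Theta_0)$, so
\begin{equation}\label{eq:Omega}
\|\Theta\|_{L^2(\Omega)}\lesssim H^{2+\eps}N^{-1},\qquad\|\Theta\|_{L^\infty(\Omega^c)}\lesssim H^4N^{-2}.
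\end{equation}

Put $F(\theta)^2=\int_{\|\eta-\theta\|\le N^{-2}}\|f^\eta\|_2^2\,d\eta$, so that $\|F\|_{L^2(\T)}\lesssim N^{-1}\|f\|_2$. By \eqref{eq:fibre}, \eqref{eq:stable}, \eqref{eq:supp} and Lemma \ref{lem:gauss},
\begin{equation}\label{eq:Kbound}
\|f*K_{N,\alpha+i\theta}\|_2\lesssim H^{-n}F(\theta)\quad\text{whenever }\Delta_{N,H}(\alpha+i\theta)\ne0 .
\end{equation}
For a measurable $U\subset\T$, consider the part of the integral \eqref{eq:piece} where $\theta\in U$. Taking absolute values inside the integral removes the dependence on $c$. The contribution of this part to the left side of \eqref{eq:two} is thus at most a constant times
\[
H^{-n}N^2\int_U\Theta F\lesssim H^{-n}N\,\|\Theta\|_{L^2(U)}\|f\|_2 .
\]
By \eqref{eq:Omega} this is $O(H^{2-n+\eps}\|f\|_2)$ for $U=\Omega$, and $O(H^{4-n}N^{-1}\|f\|_2)$ for $U=\Omega^c$. This proves \eqref{eq:two}.

For \eqref{eq:one} only the part $\theta\in\Omega^c$ needs a new argument. Uniformly in $a$, it is bounded pointwise by $N^4\int_\T|G_\alpha|\,d\alpha$, where
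\[
G_\alpha=\int_{\Omega^c}\Delta_{N,H}(\alpha+i\theta)\,e(-\theta b)\,f*K_{N,\alpha+i\theta}\,d\theta .
\]
By \eqref{eq:fibre}, $G_\alpha^\eta=\gamma(\alpha,\eta)\,T_{N,\alpha+i\eta}f^\eta$, with
\[
\gamma(\alpha,\eta)=\int_{\Omega^c}\Delta_{N,H}(\alpha+i\theta)\,e(-\theta b)\,\varphi_N(\eta-\theta)\,d\theta .
\]
Where $\gamma\neq0$ we have $\hh_N(\alpha+i\eta)\ge H/4$. The Cauchy--Schwarz inequality and \eqref{eq:Omega} give
\[
\int_\T|\gamma(\alpha,\eta)|^2d\alpha\lesssim N^{-2}\int_{\theta\in\Omega^c,\ \|\theta-\eta\|\le N^{-2}}N^{-2}\Theta(\theta)\,d\theta\lesssim H^4N^{-8}.
\]
Hence $\int_\T\|G_\alpha\|_2^2\,d\alpha\lesssim H^{4-2n}N^{-8}\|f\|_2^2$ by Lemma \ref{lem:gauss}, and \eqref{eq:one} follows.
\end{proof}

Set $N_H=(2H)^{n+3}$. There are only $O(\log 2H)$ scales below $N_H$. All the remaining scales can be handled together.

\begin{prop}\label{prop:large}
We have $\big\|\sup_{N\ge N_H}\sup_{c\in\Z[i]}|f*\sigma_{N,c}^H|\big\|_2\lesssim H^{2-n+\eps}\|f\|_2$.
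\end{prop}

For the proof, fix $H$, and let $r$ run over representatives of the classes in $\mathbb Q(i)/\Z[i]$ with $q_r\le H$. Put
\[
\Phi_r(\beta)=\Phi(q_r\beta/H)-\one_{q_r\le H/2}\,\Phi(2q_r\beta/H).
\]
Then $0\le\Phi_r\le1$, and
\begin{equation}\label{eq:beta}
|\beta|\le2H/q_r\quad\text{and}\quad q_r(1+|\beta|)\ge H/2\qquad\text{whenever }\Phi_r(\beta)\neq0 .
\end{equation}
For $N\ge N_H$, the substitution $\xi=r+\beta/N^2$ turns \eqref{eq:piece} into
\begin{equation}\label{eq:arcs}
\sigma_{N,c}^H=\sum_r\int_\C\Phi_r(\beta)\,e(-\langle r+\beta/N^2,c\rangle)\,K_{N,r+\beta/N^2}\,d\beta .
\end{equation}
The kernels here factor as
\[
K_{N,r+\beta/N^2}=\chi_r\Psi_N^\beta,\qquad\chi_r=e(\langle r,\rho\rangle),\qquad\Psi_N^\beta(z,t)=N^{-2n-2}\Psi^\beta(z/N,t/N^2),
\]
where $\Psi^\beta(z,t)=e^{-\pi|z|^2}\psi(t)\,e(\langle\beta,\rho(z,t)\rangle)$. If $q_r^2$ divides $D$, then $Dr\in\Z[i]$, so $\chi_r$ is constant on the cosets of $\Gamma_D$. The integral of $\Psi^\beta$ over $\Ha$ is
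\begin{equation}\label{eq:I}
I(\beta)=(1-2i\Re\beta)^{-n}\,\hat\psi(\Im\beta)=O\big((1+|\beta|)^{-n}\big).
\end{equation}
For $|\beta|\le2H$, the gradient of $\Psi^\beta$ is at most $H$ times a fixed rapidly decreasing function. The mean value theorem therefore gives, for $N\ge D$, for every coset $Y$ of $\Gamma_D$ and every $h\in\Gamma$,
\begin{gather}
D^{2n+1}\sum_{g\in Y}\Psi_N^\beta(g)=I(\beta)+O(HD/N),\label{eq:riemann}\\
\|\delta_h*\Psi^\beta_N-\Psi^\beta_N\|_1\lesssim H|h|/N .\label{eq:smooth}
\end{gather}
(The second estimate is trivial when $|h|>N$.)

\begin{lem}\label{lem:onefreq}
If $\Phi_r(\beta)\ne0$, then
\[
\Big\|\sup_{N\ge N_H}|f*K_{N,r+\beta/N^2}|\Big\|_2\lesssim H^{-n}\log(2H)\,\|f\|_2 .
\]
\end{lem}

\begin{proof}
Write $K_N=K_{N,r+\beta/N^2}$ and $D=q_r^2\le H^2$. Let $\mathcal F=\Gamma\cap[0,D)^{2n+1}$, a set of representatives for the cosets of $\Gamma_D$. Throughout, $N\ge N_H$.

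\emph{Step 1: a model operator.} By \eqref{eq:riemann} with $\beta=0$, we can alter $K_{N_H,r}$ on $\mathcal F$ to obtain a kernel $J$ whose sum over each coset $Y$ is exactly $\chi_r(Y)D^{-2n-1}$. The alteration has $\ell^1$ norm $O(HD/N_H)=O(H^{-n})$.

If $(q,j)\neq(0,0)$, then either $qr=j$ and $|q|\ge q_r$, or $|qr-j|\ge1/q_r$. So $\hh_{N_H}(r)\ge q_r$. By \eqref{eq:fibre}, \eqref{eq:stable} and Lemma \ref{lem:gauss} we conclude that $\|f*J\|_2\lesssim q_r^{-n}\|f\|_2$.

Put $V_N=I(\beta)\,J*W_{N,D}$. Then $|f*V_N|\le|I(\beta)|\,M_D(f*J)$. By \eqref{eq:beta} and \eqref{eq:I},
\begin{equation}\label{eq:model}
\big\|\sup_N|f*V_N|\big\|_2\lesssim H^{-n}\|f\|_2 .
\end{equation}

\emph{Step 2: the difference.} By \eqref{eq:riemann}, the sum of $K_N-V_N$ over each coset is $O(D^{-2n-1}HD/N)$. We can therefore write
\[
K_N=V_N+E_N+U_N,
\]
where $E_N$ is supported in $\mathcal F$, $\|E_N\|_1\lesssim H^3/N$, and $U_N$ has sum zero over every coset of $\Gamma_D$. Since $\sum_N\|E_N\|_1\lesssim H^{-n}$, only $U_N$ remains to be treated.

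We claim that, for some $C=C(n)$ and all $h\in\Gamma_D$,
\begin{equation}\label{eq:U}
\|f*U_N\|_2\lesssim H^{-n}\|f\|_2,\quad\sum_g|U_N(g)|(N+|g|)\lesssim N,\quad\|\delta_h*U_N-U_N\|_1\lesssim \frac{H^C|h|}N .
\end{equation}
The first bound follows from \eqref{eq:Kbound} and \eqref{eq:model}. The second holds for each of $K_N$, $J$, $W_{N,D}$ and $E_N$, and hence for $U_N$. For the third we may assume $|h|\ge1$, and then it is clear for $E_N$. For $K_N$ and $W_{N,D}$ it follows from \eqref{eq:smooth}, since $\chi_r$ and $\one_{\Gamma_D}$ are constant on cosets. For $V_N$ use
\[
\delta_h*J*W_{N,D}-J*W_{N,D}=\sum_gJ(g)\,\delta_g*\big(\delta_{g^{-1}hg}*W_{N,D}-W_{N,D}\big),
\]
together with $g^{-1}hg\in\Gamma_D$, $|g^{-1}hg|\lesssim|h|+|g|$ and $\sum_g|J(g)|(1+|g|)\lesssim N_H$.

\emph{Step 3: almost orthogonality.} Let $\mathcal U_Nf=f*U_N$ and $\tilde U_N(g)=\overline{U_N(g^{-1})}$. Then $\mathcal U_N\mathcal U_{N'}^*$ is convolution with $\tilde U_{N'}*U_N$. Write each $g\in\Gamma$ as $y_gh_g$ with $y_g\in\mathcal F$ and $h_g\in\Gamma_D$, so that $|h_g|\lesssim|g|+D$. As $\Gamma_D$ is normal, $\tilde U_{N'}$ also has sum zero over every coset. Therefore
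\[
\tilde U_{N'}*U_N=\sum_g\tilde U_{N'}(g)\,\delta_{y_g}*(\delta_{h_g}*U_N-U_N),
\]
and by \eqref{eq:U} this has $\ell^1$ norm $O(H^CN'/N)$. Taking adjoints as well, we obtain
\[
\|\mathcal U_N\mathcal U_{N'}^*\|\lesssim\min\big(H^{-2n},\ H^CN'/N,\ H^CN/N'\big).
\]
Schur's test for the operator matrix $(\mathcal U_N\mathcal U_{N'}^*)$ gives $\sum_N\|\mathcal U_Nf\|_2^2\lesssim H^{-2n}\log(2H)\|f\|_2^2$. This controls $\sup_N|\mathcal U_Nf|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
The numbers $\theta=\Im r$ are rationals with denominators at most $H^2$, so their distinct values in $\T$ are $H^{-4}$-separated. Let $\Pi_\theta$ be the projection onto the central frequencies $\eta$ with $\|\eta-\theta\|<\frac12H^{-4}$. These projections are mutually orthogonal.

Since $(2H+1)N_H^{-2}<\frac12H^{-4}$, formula \eqref{eq:fibre} shows that $f$ may be replaced by $\Pi_{\Im r}f$ in the term of \eqref{eq:arcs} indexed by $r$. Put $v(\theta)=\sum_{r:\,\Im r\equiv\theta}(H/q_r)^2$, and note that $\int\Phi_r\lesssim(H/q_r)^2$. By Lemma \ref{lem:onefreq}, the norm in question is
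\[
\lesssim H^{-n}\log(2H)\sum_\theta v(\theta)\|\Pi_\theta f\|_2\le H^{-n}\log(2H)\Big(\sum_\theta v(\theta)^2\Big)^{1/2}\|f\|_2 .
\]
Finally, $\sum_\theta v(\theta)^2$ is the mean square over $y\in\Z$ of the periodic function
\[
\sum_\theta v(\theta)e(\theta y)=\sum_{0<|q|\le H}\frac{H^2}{|q|^2}\,C_q(iy).
\]
By \eqref{eq:ram} and Lemma \ref{lem:R}(1), this mean square is $O(H^{4+\eps})$.
\end{proof}

Summing Proposition \ref{prop:single} over $2H\le N<N_H$ and adding Proposition \ref{prop:large}, we arrive at
\begin{equation}\label{eq:l2}
\|\mathcal N_Hf\|_2\lesssim H^{2-n+\eps}\|f\|_2,\qquad
\Big\|\sup_{N\ge2H}\sup_c|f*\sigma_{N,c}^H|\Big\|_2\lesssim H^{3-n}\|f\|_2 .
\end{equation}

\section{Boundedness of the maximal functions and the ergodic theorem}

\begin{proof}[Proof of sufficiency in Theorems \ref{thm:H} and \ref{thm:L}]
By \eqref{eq:red}, $A_*f\lesssim\sum_H\mathcal N_Hf$ when every $\nu_N$ is the unit mass at $0$. For a lacunary sequence, only boundedly many $\lambda_j$ belong to a given scale $N$. Choose $\nu_N(b)$ proportional to the sum of their coefficients $\omega_c$ with $\Im c=b$, and choose $\nu_N$ arbitrarily if there are no such $\lambda_j$. Then $\sup_j|B_{\lambda_j}f|\lesssim\sum_H\mathcal N_Hf$, with a constant depending on $\inf\lambda_{j+1}/\lambda_j$.

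Let $\frac n{n-1}<p<2$. Take $1<s<p$ and define $\vartheta$ by $\frac1p=\frac{1-\vartheta}s+\frac\vartheta2$. Interpolating between Proposition \ref{prop:ls} and \eqref{eq:l2} gives
\[
\|\mathcal N_Hf\|_p\lesssim H^{2-n\vartheta+\eps}\|f\|_p .
\]
As $s\to1$ we have $\vartheta\to2/p'>2/n$. So the exponent is negative for suitable $s$ and $\eps$, and we can sum over $H$. Larger $p$ follow by interpolation with the trivial $\ell^\infty$ bound for the means.
\end{proof}

\begin{proof}[Proof of the bounds in Theorem \ref{thm:K}]
Let $n\ge4$ and $p=\frac{n+1}{n-1}$. By \eqref{eq:red}, homogeneity and the Marcinkiewicz theorem, it is enough to show that
\[
\big|\big\{\sup_{N,c}|f*\sigma_{N,c}|>1\big\}\big|\lesssim\|f\|_p^p .
\]
Put $f_H=f\one_{\{|f|\le H^{2n-2}\}}$ and write
\[
f*\sigma_{N,c}=\sum_{H\le N/2}(f-f_H)*\sigma^H_{N,c}+\sum_{H\le N/2}f_H*\sigma^H_{N,c}.
\]
We have $\sum_HH^4|f-f_H|\lesssim|f|^{1+\frac2{n-1}}=|f|^p$. By \eqref{eq:crude} the first sum is $O(M_1|f|^p)$, and the weak type $(1,1)$ of $M_1$ takes care of it.

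For the second sum let $u_H=H^{3-n}\|f_H\|_2$. Since $n>3$,
\[
\sum_Hu_H^2=\sum_g|f(g)|^2\sum_{H^{2n-2}\ge|f(g)|}H^{6-2n}\lesssim\sum_g|f(g)|^{2-\frac{n-3}{n-1}}=\|f\|_p^p .
\]
Apply Proposition \ref{prop:large} to the terms with $N\ge N_H$. For the other terms, replace the supremum over $N$ by an $\ell^2$ sum and apply \eqref{eq:two}. With $\eps=\frac12$, the supremum over $N$ and $c$ of the second sum has $\ell^2$ norm
\[
\lesssim\sum_HH^{-1/2}u_H+\Big(\sum_N\Big(\sum_{H:\ 2H\le N<N_H}\big(H^{-1/2}+H/N\big)u_H\Big)^2\Big)^{1/2}.
\]
The terms containing $H^{-1/2}$ contribute $O(\sum_HH^{-1/2}\log(2H)\,u_H)$. Those containing $H/N$ contribute $O(\|u\|_{\ell^2})$, by Young's inequality on the dyadic indices. The total is $O(\|u\|_{\ell^2})=O(\|f\|_p^{p/2})$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{rem}
For $n=3$, summing \eqref{eq:two} over $H$ gives $\|\sup_c|f*\sigma_{N,c}|\|_2\lesssim\|f\|_2$ uniformly in $N$. This is the single scale bound stated in the introduction.
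\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:E}]
The maximal inequalities just proved transfer to $X$, so the set of $f\in L^p(X)$ for which the conclusion holds is closed (we may take $p<\infty$). Hence we may assume that $f$ is bounded and $\mathcal Ef=0$.

Decompose the means by \eqref{eq:red} and \eqref{eq:piece}. By the transferred form of \eqref{eq:l2}, in each case of the theorem the maximal function of the terms with $H>H_0$ has $L^2$ norm $O(H_0^{-1/2}\|f\|_2)$. It therefore suffices to prove, for fixed $H$, that
\begin{equation}\label{eq:conv}
\lim_{N\to\infty}\sup_c|f*\sigma^H_{N,c}|=0\quad\text{almost everywhere.}
\end{equation}
By \eqref{eq:l2}, the functions satisfying \eqref{eq:conv} form a closed subspace of $L^2(X)$.

Let $D=(H^2)!$ and $h\in\Gamma_D$. By \eqref{eq:arcs} and \eqref{eq:smooth},
\[
\sup_c\|\delta_h*\sigma^H_{N,c}-\sigma^H_{N,c}\|_1\le C_H|h|/N\qquad(N\ge N_H).
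\]
So the subspace contains $u*\delta_h-u$ for every bounded $u$. These functions span a dense subspace of the orthogonal complement of the $\Gamma_D$-invariant functions. Since $\mathcal Ef=0$, that complement contains $f$.
\end{proof}

\section{Sharpness of the results}

\subsection{Point masses}
Let $n\le2$. By Jacobi's formulas, $r_2(4^k)=4$ and $r_4(4^k)\le24$. Hence $|S_{4^k}|\le24$ and $|\Sigma_{16^k}|\le26$. Along these lacunary sequences, the maximal functions of $\delta_0$ are at least $\frac1{26}$ on an infinite set. They lie in no $\ell^p$ with $p<\infty$.

Let $n\ge3$. By \eqref{eq:count},
\[
\|B_*\delta_0\|_p^p=\sum_\lambda|\Sigma_\lambda|^{1-p}\gtrsim\sum_{\substack{\lambda\text{ prime}\\ \lambda\equiv1\ (4)}}\lambda^{-(n-1)(p-1)/2}.
\]
This diverges for $1\le p\le\frac{n+1}{n-1}$, which completes the proof of Theorem \ref{thm:K}.

\begin{rem}
Suppose $B_\lambda$ is defined with the commutative convolution instead. Let $f$ be the indicator of $\{|z|\le2N,\ t=0\}$. At a point $(z,t)$ with $|z|\le N$ and $|t|\le N^2$, take $\lambda=N^4+t^2$. The mean is then $\gtrsim1/r_2(\lambda)\gtrsim N^{-\eps}$. So the maximal operator has norm $\gtrsim N^{2/p-\eps}$ for every $N$.
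\end{rem}

\subsection{An obstruction from the split primes}
For $n\ge3$ and $p>1$, point masses say nothing about lacunary sequences. The following example takes their place.

\begin{prop}\label{prop:lower}
Let $n\ge3$, and let $\mathcal C$ be a set of Gaussian integers $c$ with $S_c\ne\emptyset$. Suppose that for all coprime positive integers $a,D$ there is $c\in\mathcal C$ with $c\equiv a\pmod D$. Then
\[
\mathcal Af=\sup_{c\in\mathcal C}|S_c|^{-1}|f*\one_{S_c}|
\]
is not of weak type $(p,p)$ for any $1\le p\le\frac n{n-1}$.
\end{prop}

\begin{proof}
By interpolation with $\ell^\infty$ it is enough to treat $p=\frac n{n-1}$. Suppose the weak type bound holds. Transfer it to the finite group $\Gamma/\Gamma_D$ with its uniform probability measure, and write $\E$ for the mean. As $p>1$, we get
\begin{equation}\label{eq:finite}
\E\,\mathcal Af\lesssim(\E|f|^p)^{1/p}\quad\text{uniformly in }D .
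\end{equation}

Let $P$ run over a finite set of primes congruent to $1$ modulo $4$. Put $D=\prod P$ and $L=\sum1/P$. For each $P$ choose a Gaussian prime $\varpi_P$ of norm $P$, so that $\Z[i]/(\varpi_P)\cong\Z/P\Z$. Define
\[
Z_P=\{(z,t):z\equiv0\ (\mathrm{mod}\ \varpi_P),\ t\equiv0\ (\mathrm{mod}\ P)\},\qquad f_P=P^{n-1}\one_{Z_P},\qquad f=\sum_Pf_P .
\]
The set $Z_P$ has probability $P^{-n-1}$, and the $f_P$ are independent by the Chinese remainder theorem. Use $f^{p-1}\le f_P^{p-1}+(f-f_P)^{p-1}$, then independence and Jensen's inequality. This gives
\begin{equation}\label{eq:fnorm}
\E f^p=\sum_P\E(f_Pf^{p-1})\le\sum_P\E f_P^p+(\E f)^p\le L+1 .
\end{equation}

We now select a sphere for each $g=(z,t)$. Let $a(g)$ be the invertible residue modulo $D$ determined by the following conditions: $a(g)\equiv\rho(g)\pmod{\varpi_P}$ if $\varpi_P\nmid\rho(g)$, and $a(g)\equiv1\pmod P$ otherwise. Choose $c(g)\in\mathcal C$ congruent to $a(g)$ modulo $D$, and depending only on $a(g)$.

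Suppose that $\varpi_P\nmid\rho(g)$, that $h=(w,s)\in S_{c(g)}$, and that $w\equiv z\pmod{\varpi_P}$. By the group law,
\[
\rho(gh^{-1})=\rho(g)+\overline{c(g)}-2z\cdot\bar w\equiv\rho(g)+\overline{\rho(g)}-2|z|^2=0\pmod{\bar\varpi_P}.
\]
The real part $|z-w|^2$ of $\rho(gh^{-1})$ is divisible by $P$. So its imaginary part is divisible by $\bar\varpi_P$, and hence by $P$. Thus $gh^{-1}\in Z_P$.

For fixed $z$ and uniformly distributed $t$, the vector $(\rho(g)\bmod\varpi_P)_P$ is uniformly distributed. It is therefore independent of $z$. Condition on this vector, which fixes $c(g)$. For each $h\in S_{c(g)}$ the event $z\equiv w\pmod{\varpi_P}$ then has probability $P^{-n}$. Consequently
\[
\E\,\mathcal Af\ge\sum_PP^{n-1}\Big(1-\frac1P\Big)P^{-n}\ge\frac L2 .
\]
Since $L$ can be arbitrarily large, this contradicts \eqref{eq:finite} and \eqref{eq:fnorm}.
\end{proof}

\begin{proof}[Proof of necessity in Theorems \ref{thm:H} and \ref{thm:L}]
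The case $n\le2$ was settled above, so let $n\ge3$. The lacunary sequence $a_j=j!+j$ meets every residue class to every modulus. Proposition \ref{prop:lower} therefore gives all the claims about horizontal spheres.

For Kor\'anyi spheres we use Hecke's theorem \cite{He}: every invertible residue class of $\Z[i]$ modulo $D$ contains infinitely many Gaussian primes in any given open sector. Enumerate the coprime pairs $(a,D)$. For the $j$-th pair choose a Gaussian prime $c_j\equiv a\pmod D$ with $|\arg c_j|<\pi/4$, in such a way that $|c_{j+1}|\ge2|c_j|$ for all $j$. Then $\lambda_j=|c_j|^2$ is lacunary, and $r_2(\lambda_j)\le8$. By \eqref{eq:count},
\[
|\Sigma_{\lambda_j}|\lesssim|c_j|^{n-1}\lesssim r_{2n}(\Re c_j)=|S_{c_j}| .
\]
Hence $B_{\lambda_j}f\gtrsim|S_{c_j}|^{-1}f*\one_{S_{c_j}}$ for $f\ge0$, and Proposition \ref{prop:lower} applies with $\mathcal C=\{c_j\}$.
\end{proof}

\end{document}
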